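\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\SSS}{{\mathcal S}}
\newcommand{\diff}[1]{\mathrm{Diff}_{#1}(\C^{n},0)}

\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{teol}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\begin{document}

\title[Flows in the closure of groups of local diffeomorphisms]
{Flows in the closure of groups of local complex analytic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC class. Primary: 37F75, 37C85; Secondary: 32H50, 32M25}
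\maketitle

\section*{Abstract}
Rib\'{o}n proved that several non-solvability conditions on a group of germs of
biholomorphisms of $(\C^{n},0)$ force its generic orbits to be recurrent. We prove that,
under the same conditions, the closure of the group contains flows of holomorphic vector
fields. For a non-solvable unipotent group, and outside a set whose volume is flat at the
origin, every orbit closure contains a complex manifold of positive dimension; the orbits
are locally dense unless the group preserves a formal foliation. This is a version, in every
dimension, of the density theorem of Shcherbakov and Nakai.

\section{Introduction}
Let $\diff{}$ be the group of germs of biholomorphisms of $\C^{n}$ fixing the origin.
One would like to read the size of the orbits of a subgroup $G$ from its algebraic
structure. For $n=1$ the answer is due to Shcherbakov \cite{Sh} and Nakai \cite{Na}: a
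non-solvable group approximates flows of holomorphic vector fields, and its orbits are
locally dense outside a real analytic curve.

In higher dimension the general result is the recurrence theorem of Rib\'{o}n
\cite[Theorem 1]{Ri}, which extends work of Rebelo and Reis for $n=2$ \cite{RR} and has
recently been applied to the stability of foliations \cite{Ri2}. Under any of the five
conditions below it provides non-trivial elements converging to the identity, and hence the
recurrence of the points outside a countable union of analytic sets. It does not exclude that
all orbit closures are totally disconnected, and the introduction of \cite{Ri} leaves open how
to extend the one-dimensional density results. We keep the hypotheses and obtain flows.

We say that a pseudogroup {\it represents} a finite set $\SSS \subset \diff{}$ if it is
generated by one representative of each element of $\SSS$; the domains can be arbitrarily
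small. A vector field is {\it in the closure} of a pseudogroup if its real flow is locally
uniformly approximated by elements of the pseudogroup (Definition \ref{def:closure}). A
measurable set $E \subset \C^{n}$ is {\it flat} if $\mathrm{vol}(E \cap \B_{r})=O(r^{N})$ as
$r \to 0$ for every $N$, where $\B_{r}=\{|z|<r\}$. We write $j^{1}G$ for the group of linear
parts of $G$, $\overline{j^{1}G}$ for its closure in $\mathrm{GL}(n,\C)$, and
$\overline{(j^{1}G)}_{0}$ for the identity component of this real Lie group.

\begin{teol}
\label{teo:main}
Assume that a subgroup $G$ of $\diff{}$ has one of the following properties:
\begin{enumerate}
\item $G$ is not solvable and its linear parts are unipotent;
\item $G$ is not virtually solvable and the eigenvalues of its linear parts have modulus $1$;
\item the group $\overline{(j^{1}G)}_{0}$ is not solvable;
\item all finite index subgroups of $j^{1}G$ are irreducible and $\overline{(j^{1}G)}_{0}$
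contains a non-scalar matrix;
\item all finite index subgroups of $j^{1}G$ are irreducible and $\overline{j^{1}G}$ has
non-discrete image in $\mathrm{PGL}(n,\C)$.
\end{enumerate}
Then $G$ has a finite subset $\SSS$ with the following property. For every pseudogroup $\PP$
representing $\SSS$ there is an open set $\Omega$ with flat complement such that, near each
$p \in \Omega$, the closure of $\PP$ contains a holomorphic vector field that does not vanish at
$p$. In particular the closure of the orbit of $p$ contains a real analytic arc through $p$.
\end{teol}

Theorem \ref{teo:main} follows from two more precise statements. The first one concerns the
subgroup $G^{1}$ of elements of $G$ that are tangent to the identity. Each $g \in G^{1}$ is the
time one map of a formal vector field $\log g$. Let $\hat{K}_{n}$ be the field of fractions of
$\C[[z_{1},\ldots,z_{n}]]$ and let $(G^{1})^{(j)}$ be the $j$th derived group of $G^{1}$. We put
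\[ d(G)=\min_{j \geq 0} \ \dim_{\hat{K}_{n}} \mathrm{span}_{\hat{K}_{n}}
\{ \log g : g \in (G^{1})^{(j)} \} . \]
Thus $0 \leq d(G) \leq n$, and $d(G) \geq 1$ exactly when $G^{1}$ is not solvable.

\begin{teol}
\label{teo:uni}
Let $G$ be a subgroup of $\diff{}$ such that $G^{1}$ is not solvable, and let $d=d(G)$. There is
a finite set $\SSS \subset G^{1}$ such that every pseudogroup $\PP$ representing $\SSS$ admits an
open set $\Omega$, with flat complement, that has the following properties.
\begin{itemize}
\item[(a)] Near each $p \in \Omega$ there are holomorphic vector fields $X_{1},\ldots,X_{d}$,
$\C$-linearly independent at $p$, whose complex multiples are in the closure of $\PP$.
\item[(b)] The closure of the orbit of each $p \in \Omega$ contains a complex submanifold of
dimension $d$ through $p$.
\item[(c)] If $d=n$, the orbit of each $p \in \Omega$ is dense in the connected component of
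$\Omega$ that contains $p$.
\end{itemize}
\end{teol}

The dimension $d$ cannot be increased in general (Remark \ref{rem:sharp}), and $d=n$ unless $G$
preserves a formal foliation (Corollary \ref{cor:fol}). For instance, (c) applies to every
non-solvable group of area-preserving germs of $(\C^{2},0)$ tangent to the identity, such as the
one generated by $(x+y^{2},y)$ and $(x,y+x^{2})$.

The second statement concerns the linear parts. Let ${\mathfrak p}(G)$ be the last term of the
derived series of the real Lie algebra of $\overline{j^{1}G}$. It is non-zero exactly when
Condition (3) holds.

\begin{teol}
\label{teo:lin}
Let $G$ be a subgroup of $\diff{}$ with ${\mathfrak p}(G) \neq 0$. There is a finite set
$\SSS \subset G$ such that every pseudogroup $\PP$ representing $\SSS$ admits a ball $V$,
centered at $0$, that has the following properties.
\begin{itemize}
\item[(a)] Every element of ${\mathfrak p}(G)$ is the linear part of a holomorphic vector field
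on $V$ that vanishes at $0$ and is in the closure of $\PP$.
\item[(b)] The common zeros of these fields lie in a complex submanifold of $V$ of codimension
$2$. All the points of $V$ outside it are recurrent.
\item[(c)] If ${\mathfrak p}(G)v=\C^{n}$ for all $v \neq 0$, then the orbit of each point of
$V \setminus \{0\}$ is dense in $V$.
\end{itemize}
\end{teol}

Under Conditions (3), (4) and (5), the countable union of analytic sets in \cite{Ri} is thus
replaced with a single submanifold. Item (c) applies when $j^{1}G$ is dense in
$\mathrm{SL}(n,\C)$, $n \geq 2$, or in the complex symplectic group.

For $n \geq 2$, flows in the closure of a pseudogroup were constructed by Loray and Rebelo
\cite{LR} for non-discrete pseudogroups containing a hyperbolic contraction, and by Belliart
\cite{Be} for generators close to the identity and in general position. Our results need neither a
contraction nor genericity; for example, they apply to volume-preserving groups.

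One point is left open. We do not prove that the complement of $\Omega$ in Theorem
\ref{teo:uni} has measure zero near the origin, and for $n=1$ Nakai's description of the
exceptional set is more precise than ours. The almost everywhere recurrence of \cite{Ri} of
course holds simultaneously with Theorem \ref{teo:uni}, after enlarging $\SSS$.

\subsection{Almost perfect families}
Following Ghys \cite{Gh}, the papers \cite{RR,Ri} use iterated commutators to produce elements
$g_{j} \to Id$. To get a flow one needs more: a normalization $(g_{j}-Id)/\delta_{j}$ must have a
non-zero limit. In \cite{LR} this is achieved by means of the contraction.

We use a different mechanism. Suppose that a pseudogroup contains approximations of the maps
$Id+\delta X_{a}$, where each vector field $X_{a}$ is, up to a small defect $\rho_{a}$, a linear
combination of the brackets $[X_{b},X_{c}]$. Products of commutators then reproduce the family
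$(X_{a})$ at a smaller scale, as in the Solovay--Kitaev algorithm \cite{DN}. The trouble is that
the defects may grow when this is repeated. The main observation of this paper is that the defect is
{\it squared} if one adds the fields $[X_{a},\rho_{b}]$ to the family. This gives a Newton scheme,
with a growing number of vector fields, that converges (Theorem \ref{teo:crit}). The resulting
criterion can be seen as an infinite-dimensional counterpart of the stability of dense subgroups of
perfect Lie groups (cf. \cite{BG}).

Theorem \ref{teo:lin} follows by applying the criterion at the origin. This is impossible for a
group tangent to the identity, since brackets increase the order of vanishing. We apply it instead
on a very small ball around a point $p \neq 0$. The almost perfect family comes from the
stabilization of jets along the derived series, and it is approximated by elements of the group
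through a rounding procedure in a free nilpotent group.

\section{Preliminaries and notations}
We identify vector fields on open subsets of $\C^{n}$ with maps to $\C^{n}$, and we write
$\|X\|_{r}=\sup_{\B_{r}}|X|$. The time one map of $X$ is $\exp X$. Our conventions are
\[ [f,g]=f \circ g \circ f^{-1} \circ g^{-1}, \qquad [X,Y]=DX \cdot Y-DY \cdot X . \]
With this sign, the bracket of linear fields is the commutator of matrices and
$\exp X \circ \exp Y$ is given by the usual Baker--Campbell--Hausdorff formula.

\subsection{The closure of a pseudogroup}
Let $\PP$ be a pseudogroup of biholomorphisms between open subsets of $\C^{n}$. The contents of
this subsection are standard (cf. \cite{Na,LR,Be}).

\begin{defi}
\label{def:closure}
A holomorphic vector field $X$ on an open set $U$ is {\it in the closure} of $\PP$ if, for every
open set $W \Subset U$ and every $\tau \in \R$ such that the flow of $X$ is defined on
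$\overline{W}$ up to time $\tau$, the map $\exp(\tau X)_{|W}$ is a uniform limit of elements of
$\PP$ defined on $W$.
\end{defi}

\begin{lem}
\label{lem:euler}
Suppose that for each open set $W \Subset U$ there are $g_{j} \in \PP$ defined on $W$ and
$\delta_{j} \to 0^{+}$ such that $(g_{j}-Id)/\delta_{j} \to X$ uniformly on $W$. Then $X$ is in the
closure of $\PP$. The fields on $U$ in the closure of $\PP$ form a real Lie algebra.
\end{lem}
\begin{proof}
We have $g_{j}^{\pm 1}=\exp(\pm \delta_{j}X)+o(\delta_{j})$ on compact subsets of $W$. The
convergence of Euler's method gives $g_{j}^{\lfloor \tau/\delta_{j} \rfloor} \to \exp(\tau X)$ along
the trajectories that stay in such a subset. This proves the first claim. If $X,Y$ are in the
closure and $\tau>0$ is small, the maps
\begin{gather*}
\exp(\tau X) \circ \exp(\tau Y)=Id+\tau(X+Y)+O(\tau^{2}), \\
[\exp(\tau X),\exp(\tau Y)]=Id+\tau^{2}[X,Y]+O(\tau^{3})
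\end{gather*}
are approximated within $\tau^{3}$ on $W$ by elements of $\PP$, and the first claim applies.
\end{proof}

\begin{rem}
\label{rem:orbits}
The closure $F$ of an orbit is $\PP$-invariant, so it is invariant under the flows of the fields in
the closure of $\PP$. Suppose that such fields span the real tangent space at every point of a
connected open set $U$. Then $F \cap U$ is open and closed in $U$. Hence every orbit that meets $U$
is dense in $U$.
\end{rem}

\subsection{Estimates}
Let $0<s<r$. Cauchy's inequality gives $\|DX\|_{r-s} \leq \|X\|_{r}/s$, and so
\begin{equation}
\label{equ:bracket}
\|[X,Y]\|_{r-s} \leq \frac{2}{s} \|X\|_{r} \|Y\|_{r} .
\end{equation}

\begin{lem}
\label{lem:prod}
Let $h_{l}=Id+u_{l}$, $1 \leq l \leq L$, be holomorphic on $\B_{r}$, with
$T:=\sum_{l}\|u_{l}\|_{r} \leq s/2$. Then $h=h_{L} \circ \cdots \circ h_{1}$ is defined on
$\B_{r-s}$ and $\|h-Id-\sum_{l}u_{l}\|_{r-s} \leq 2T^{2}/s$.
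\end{lem}
\begin{proof}
The partial compositions move a point of $\B_{r-s}$ by at most $T$. Hence they keep it in
$\B_{r-s/2}$, where $u_{l}$ has Lipschitz constant $2\|u_{l}\|_{r}/s$.
\end{proof}

The next lemma is a second order form of the commutator estimate of \cite{Gh,LR}.

\begin{lem}
\label{lem:comm}
Let $f=Id+u$ and $g=Id+v$ be injective and holomorphic on $\B_{r}$, with
$\|u\|_{r} \leq \alpha$, $\|v\|_{r} \leq \beta$ and $0<\alpha,\beta \leq s/20$. Then $[f,g]$ is
defined on $\B_{r-s}$ and
\[ \|[f,g]-Id-[u,v]\|_{r-s} \leq 2000 \, s^{-2} \alpha \beta \max(\alpha,\beta) . \]
\end{lem}
\begin{proof}
Let $|\lambda|<s/(10\alpha)$ and $|\mu|<s/(10\beta)$. On $\B_{r-s/2}$ the maps $\lambda u$ and
$\mu v$ are bounded by $s/10$ and are $1/5$-Lipschitz. By the contraction principle, $Id+\lambda u$
and $Id+\mu v$ have inverses on $\B_{r-3s/5}$ that depend holomorphically on the parameters. Thus
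$\Phi(\lambda,\mu)=[Id+\lambda u,Id+\mu v]-Id$ is defined on $\B_{r-s}$ and bounded by $s$. It
vanishes if $\lambda\mu=0$, so $\Phi=\lambda\mu\Psi$ with $|\Psi| \leq 100\alpha\beta/s$. A second
order expansion gives $\Psi(0,0)=[u,v]$. Now apply the Schwarz lemma to
$\lambda \mapsto \Psi(\lambda,\lambda)-\Psi(0,0)$ at $\lambda=1$.
\end{proof}

We will need to approximate convex combinations by averages, with an error that does not depend on
the number of terms. The argument is Maurey's empirical method \cite{Pi}.

\begin{lem}
\label{lem:sample}
Let ${\mathcal W}$ be a finite set of holomorphic vector fields bounded by $M$ on $\B_{r}$, and let
$Y$ be in its convex hull. For every integer $L \geq 1$ there are
$W_{1},\ldots,W_{L} \in {\mathcal W}$ such that
$\|Y-L^{-1}\sum_{l}W_{l}\|_{r-s} \leq (r/s)^{n}ML^{-1/2}$.
\end{lem}
\begin{proof}
Choose the $W_{l}$ independently at random, with mean $Y$, and put $E=Y-L^{-1}\sum_{l}W_{l}$. The
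expectation of $\int_{\B_{r}}|E|^{2}$ is at most $\mathrm{vol}(\B_{r})M^{2}/L$, so some choice
satisfies this bound. Since $|E|^{2}$ is subharmonic, we have
$|E(z)|^{2} \leq \mathrm{vol}(\B_{s})^{-1}\int_{\B_{r}}|E|^{2}$ for $z \in \B_{r-s}$.
\end{proof}

\section{A criterion for the existence of flows}
In this section $\PP$ is an arbitrary pseudogroup of biholomorphisms between open subsets of
$\C^{n}$; no fixed point is assumed. The field $\F$ is $\R$ or $\C$.

\begin{defi}
A finite family $(X_{a})_{a \in I}$ of holomorphic vector fields on $\B_{r}$ is an
$(r,K,\eta)$-{\it system} over $\F$ for $\PP$ if the following holds for each $a \in I$.
\begin{itemize}
\item[(S1)] There are constants $q_{a}^{bc} \in \F$ with $\sum_{b,c}|q_{a}^{bc}| \leq K$ and
\[ \Big\| X_{a}-\sum_{b,c \in I}q_{a}^{bc}[X_{b},X_{c}] \Big\|_{r} \leq \eta . \]
\item[(S2)] For each $\lambda \in \{1,i\} \cap \F$ there is $g \in \PP$, defined on $\B_{r}$, with
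\[ \| \eta^{-8}(g-Id)-\lambda X_{a} \|_{r} \leq \eta . \]
\end{itemize}
\end{defi}

\begin{teo}
\label{teo:crit}
There is an integer $\kappa \geq 1$, depending only on $n$, with the following property. Let
$K \geq 1$ and $0<\eta \leq (4K)^{-\kappa}$, and let $(X_{a})_{a \in I}$ be a $(1,K,\eta)$-system
over $\F$ for $\PP$ with $\|X_{a}\|_{1} \leq 1$. Then there are holomorphic vector fields
$X_{a}^{\infty}$ on $\B_{1/2}$ such that $\|X_{a}^{\infty}-X_{a}\|_{1/2} \leq 2\sqrt{\eta}$ and
$\lambda X_{a}^{\infty}$ is in the closure of $\PP$ for all $a \in I$ and $\lambda \in \F$.
\end{teo}

The theorem is obtained by iterating the next proposition. It is essential that no constant depends
on the cardinality of $I$.

\begin{pro}
\label{pro:step}
There is an integer $c_{0}=c_{0}(n) \geq 1$ with the following property. Let
$1/2 \leq r-s<r \leq 1$, $K \geq 1$ and $0<\eta \leq (s/K)^{c_{0}}$. Let $(X_{a})_{a \in I}$ be an
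$(r,K,\eta)$-system with $\|X_{a}\|_{r} \leq 2$. Then there is an $(r-s,2K,\eta^{3/2})$-system
$(X_{a}')_{a \in I'}$, with $I \subset I'$, such that $\|X_{a}'-X_{a}\|_{r-s} \leq \sqrt{\eta}$ for
$a \in I$ and $\|X_{a}'\|_{r-s} \leq \sqrt{\eta}$ for $a \in I' \setminus I$.
\end{pro}

We prove it by means of two lemmas. Until the end of its proof, $A \preceq B$ means
$A \leq (K/s)^{c}B$, where $c$ depends only on $n$ (and not on $c_{0}$), and $O^{*}(B)$ denotes a
field of norm $\preceq B$. Since $K/s \geq 2$, numerical constants are absorbed by this notation.
Each use of (\ref{equ:bracket}) or of Lemmas \ref{lem:prod}, \ref{lem:comm} and \ref{lem:sample}
reduces the radius by $s/100$. There are fewer than $100$ successive reductions, so all the
estimates hold on $\B_{r-s}$ and we omit the radii. The smallness hypotheses of those lemmas hold
if $c_{0}$ is large.

Put $\delta=\eta^{8}$. By (S2) there are elements $Id+\delta U_{a}$ of $\PP$ with
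$\|U_{a}-X_{a}\| \leq \eta$ and, if $\F=\C$, elements $Id+\delta V_{a}$ with
$\|V_{a}-iX_{a}\| \leq \eta$. If $\F=\R$ we set $Y_{a}=U_{a}$. If $\F=\C$ we set
\[ Y_{a}=(U_{a}-iV_{a})/2, \qquad \sigma_{a}=(U_{a}+iV_{a})/2 . \]
Then $\|Y_{a}-X_{a}\| \leq \eta$ and $\|\sigma_{a}\| \leq \eta$.

\begin{lem}
\label{lem:real}
Let $Q$ be an $\F$-linear combination of the fields $[Y_{a},Y_{b}]$ and $[Y_{a},[Y_{b},Y_{c}]]$ in
which the moduli of the coefficients add up to at most $8K^{2}$. Then there is $h \in \PP$, defined
on $\B_{r-s}$, with $\delta^{-3/2}(h-Id)=Q+O^{*}(\eta^{2})$.
\end{lem}
\begin{proof}
Let ${\mathcal W}_{2}$ and ${\mathcal W}_{3}$ be the sets of brackets $[W,W']$ and $[W,[W',W'']]$
whose entries are among the $U_{a}$ and, if $\F=\C$, the $V_{a}$. Both sets contain $0$ and are
invariant under change of sign. We claim that
\[ Q=Q_{2}+Q_{3}+O^{*}(\eta^{2}), \]
where $Q_{\nu}/M$ is in the convex hull of ${\mathcal W}_{\nu}$ and $M=16K^{2}$. This is clear if
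$\F=\R$. If $\F=\C$, consider a term $\gamma\, w(Y)$ of $Q$, where $w$ is a bracket of degree
$\nu \in \{2,3\}$. By multilinearity, $\gamma\, w(Y)+\overline{\gamma}\, w(\sigma)$ is a {\it real}
combination of elements of ${\mathcal W}_{\nu}$, and the moduli of its coefficients add up to at
most $2|\gamma|$. Since $\nu \geq 2$ we have $w(\sigma)=O^{*}(\eta^{2})$, and the claim follows.

Let $L_{\nu}=\lceil M\delta^{3/2-\nu} \rceil$, so that $M \leq L_{\nu}\delta^{\nu-3/2} \leq 2M$.
Lemma \ref{lem:sample}, applied to $Q_{\nu}/(L_{\nu}\delta^{\nu-3/2})$, gives
$W_{\nu,l} \in {\mathcal W}_{\nu}$, $1 \leq l \leq L_{\nu}$, with
\[ \Big\| Q_{\nu}-\delta^{\nu-3/2}\sum_{l}W_{\nu,l} \Big\| \preceq L_{\nu}^{-1/2}
\leq \delta^{1/4}=\eta^{2} . \]
Let $h_{\nu,l} \in \PP$ be the commutator of maps $Id+\delta U_{a}$, $Id+\delta V_{a}$ that
corresponds to $W_{\nu,l}$. One or two applications of Lemma \ref{lem:comm} give
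$h_{\nu,l}=Id+\delta^{\nu}W_{\nu,l}+O^{*}(\delta^{\nu+1})$. In particular
$\sum_{\nu,l}\|h_{\nu,l}-Id\| \preceq \delta^{3/2}$. By Lemma \ref{lem:prod}, the composition $h$ of
all the $h_{\nu,l}$ satisfies
\[ h-Id=\sum_{\nu,l}\delta^{\nu}W_{\nu,l}+O^{*}(\delta^{5/2})
=\delta^{3/2}\big(Q+O^{*}(\eta^{2})\big) . \qedhere \]
\end{proof}

Next we define the new family. We can assume $q_{a}^{bc}=-q_{a}^{cb}$, because antisymmetrizing does
not increase $\sum_{b,c}|q_{a}^{bc}|$. For $a,e \in I$ put
\begin{equation}
\label{equ:new}
X_{a}'=\sum_{b,c}q_{a}^{bc}[Y_{b},Y_{c}], \qquad \rho_{a}=Y_{a}-X_{a}', \qquad
Z_{ae}=4K[Y_{a},\rho_{e}] .
\end{equation}
By (S1) and (\ref{equ:bracket}) we have $\rho_{a}=O^{*}(\eta)$ and $Z_{ae}=O^{*}(\eta)$.

\begin{lem}
\label{lem:newton}
For all $a,e \in I$ we have
\begin{align}
Z_{ae}&=2\sum_{b,c}q_{a}^{bc}[X_{b}',Z_{ce}]+O^{*}(\eta^{2}), \label{equ:z} \\
X_{a}'&=\sum_{b,c}q_{a}^{bc}[X_{b}',X_{c}']
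+\frac{1}{K}\sum_{b,c,b',c'}q_{a}^{bc}q_{b}^{b'c'}[X_{b'}',Z_{c'c}]+O^{*}(\eta^{2}). \label{equ:x}
\end{align}
\end{lem}
\begin{proof}
We have $[Y_{a},\rho_{e}]=[X_{a}',\rho_{e}]+[\rho_{a},\rho_{e}]$, and the last term is
$O^{*}(\eta^{2})$. The Jacobi identity and the antisymmetry of the coefficients give
\[ 4K[X_{a}',\rho_{e}]
=4K\sum_{b,c}q_{a}^{bc}\big([Y_{b},[Y_{c},\rho_{e}]]-[Y_{c},[Y_{b},\rho_{e}]]\big)
=2\sum_{b,c}q_{a}^{bc}[Y_{b},Z_{ce}] . \]
Since $[Y_{b}-X_{b}',Z_{ce}]=O^{*}(\eta^{2})$, we get (\ref{equ:z}). Next, the identity
\[ [Y_{b},Y_{c}]=[X_{b}',X_{c}']+[Y_{b},\rho_{c}]-[Y_{c},\rho_{b}]-[\rho_{b},\rho_{c}] \]
yields
\[ X_{a}'=\sum_{b,c}q_{a}^{bc}[X_{b}',X_{c}']+\frac{1}{2K}\sum_{b,c}q_{a}^{bc}Z_{bc}
+O^{*}(\eta^{2}) . \]
Substituting (\ref{equ:z}) for $Z_{bc}$ gives (\ref{equ:x}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:step}]
The new family consists of the $X_{a}'$ and the $Z_{ae}$, so $I'=I \sqcup (I \times I)$. In each of
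(\ref{equ:z}) and (\ref{equ:x}) the moduli of the coefficients add up to at most $2K$. By
(\ref{equ:new}), Lemma \ref{lem:real} applies to $\lambda X_{a}'$ and $\lambda Z_{ae}$ for
$\lambda \in \{1,i\} \cap \F$, since $4K(1+K) \leq 8K^{2}$. Notice that
$\delta^{3/2}=(\eta^{3/2})^{8}$. If $c_{0}$ is large enough, all the terms $O^{*}(\eta^{2})$ are
bounded by $\eta^{3/2}$, and the fields $X_{a}'-X_{a}$ and $Z_{ae}$, which are $O^{*}(\eta)$, are
bounded by $\sqrt{\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:crit}]
Let $\kappa=2c_{0}$. For $j \geq 0$ put
\[ r_{j}=\tfrac{1}{2}+2^{-j-1}, \quad s_{j}=2^{-j-2}, \quad K_{j}=2^{j}K, \quad
\eta_{j}=\eta^{(3/2)^{j}} . \]
Since $2(3/2)^{j} \geq j+1$, we have $\eta_{j} \leq (4K)^{-c_{0}(j+1)} \leq (s_{j}/K_{j})^{c_{0}}$.
Since $\eta \leq 1/16$, we have $\sum_{j}\sqrt{\eta_{j}} \leq 2\sqrt{\eta}<1$. Hence Proposition
\ref{pro:step} can be applied indefinitely, and it produces $(r_{j},K_{j},\eta_{j})$-systems
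$(X_{a}^{j})_{a \in I_{j}}$ bounded by $2$. For $a \in I$ the sequence $(X_{a}^{j})_{j}$ converges
uniformly on $\B_{1/2}$ to a field $X_{a}^{\infty}$ within $2\sqrt{\eta}$ of $X_{a}$. By (S2), for
$\lambda \in \{1,i\} \cap \F$ there are $g_{j} \in \PP$ with
$\eta_{j}^{-8}(g_{j}-Id) \to \lambda X_{a}^{\infty}$ uniformly on $\B_{1/2}$. We conclude by Lemma
\ref{lem:euler}.
\end{proof}

\section{Groups tangent to the identity}
In this section we prove Theorem \ref{teo:uni}. We assume that $G^{1}$ is not solvable, and we fix
$d=d(G)$ and $k=60\kappa$, where $\kappa$ is given by Theorem \ref{teo:crit}.

\subsection{Relations between formal jets}
The exponential is a bijection from the formal vector fields of order at least $2$ onto the formal
diffeomorphisms tangent to the identity. On jets of any fixed order at $0$ it is the exponential of
a unipotent group.

By a {\it monomial} of degree $|w|=l$ we mean an element
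$w=[x_{a_{1}},[x_{a_{2}},\ldots,x_{a_{l}}]]$ of the free Lie algebra on $x_{1},\ldots,x_{m}$. The
monomials span this algebra. If $A=(A_{1},\ldots,A_{m})$ consists of fields of order at least $2$,
then $w(A)$ has order at least $|w|+1$.

For a formal or holomorphic field $Y$ we put
$J^{l}Y=(\partial^{\alpha}Y/\alpha!)_{|\alpha| \leq l}$. This is a finite tuple of series or of
functions. The Leibniz rule gives a bilinear map $\beta_{l}$, with constant coefficients, such that
\begin{equation}
\label{equ:beta}
J^{l}[X,Y]=\beta_{l}(J^{l+1}X,J^{l+1}Y) .
\end{equation}
We will use that a linear subspace of a finite-dimensional space over a valued field is closed, since
it is defined by linear equations.

\begin{lem}
\label{lem:rel1}
There are $f_{1},\ldots,f_{m} \in G^{1}$ whose logarithms $A_{a}=\log f_{a}$ have the following
properties: $A_{1},\ldots,A_{d}$ are linearly independent over $\hat{K}_{n}$, and for each $a$
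\begin{equation}
\label{equ:rel1}
J^{k+2}A_{a}=\sum_{b,c}\hat{q}_{a}^{bc}\,J^{k+2}[A_{b},A_{c}] \quad \text{with }
\hat{q}_{a}^{bc} \in \hat{K}_{n} .
\end{equation}
\end{lem}
\begin{proof}
Let $E_{j}$ be the $\hat{K}_{n}$-span of $\{J^{k+2}\log h : h \in (G^{1})^{(j)}\}$. These spaces
decrease, so $E_{j}=E_{j+1}$ for some $j$. Let $H=(G^{1})^{(j)}$, and let ${\mathfrak h}$ be the
closure in the Krull topology of the complex span of $\log H$. Given $f,g \in H$, every jet at $0$ of
$\log(f^{l}gf^{-l})=e^{l\,\mathrm{ad}\log f}\log g$ is a polynomial in $l \in {\mathbb Z}$, and its
linear coefficient is the jet of $[\log f,\log g]$. Hence ${\mathfrak h}$ is a Lie algebra.

By the Baker--Campbell--Hausdorff formula, the logarithm of an element of $[H,H]$ is then a Krull
limit of linear combinations of brackets $[\log f,\log g]$ with $f,g \in H$. Therefore
$E_{j}=E_{j+1}$ is contained in the $\hat{K}_{n}$-span of the vectors $J^{k+2}[\log f,\log g]$.
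Finitely many pairs $(f,g)$ suffice to generate this span. We take their entries, together with $d$
elements of $H$ with independent logarithms.
\end{proof}

The finite set in Theorem \ref{teo:uni} will be $\SSS=\{f_{1},\ldots,f_{m}\}$.

Products of elements of the group only approximate real combinations of vector fields. To obtain
complex flows we need relations with real coefficients. Let ${\mathbb E}$ be the field of fractions
of $\C[[z,\overline{z}]]$, where $z$ and $\overline{z}$ are independent sets of variables.
Conjugation exchanges them and conjugates the coefficients. We call its fixed elements {\it real}.

\begin{lem}
\label{lem:rel2}
For each $a$ and each $\lambda \in \{1,i\}$ there is a finite relation
\begin{equation}
\label{equ:rel2}
\lambda J^{k+1}A_{a}=\sum_{|w| \geq 2}\hat{r}_{w}\,J^{k+1}w(A)
\end{equation}
with real coefficients $\hat{r}_{w} \in {\mathbb E}$.
\end{lem}
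\begin{proof}
Let $\Delta \in \C[[z]] \setminus \{0\}$ be a common denominator of the $\hat{q}_{a}^{bc}$, and let
$e$ be its order. Let $M_{l}$ be the $\C[[z]]$-module generated by the $J^{k+1}w(A)$ with $|w|=l$.
We have $\Delta M_{l} \subset M_{l+1}$. For $l=1$ this follows from (\ref{equ:rel1}); for
$w=[x_{a},w']$ it follows by applying $\beta_{k+1}(\,\cdot\,,J^{k+2}w'(A))$ to (\ref{equ:rel1}).
Thus for every $l \geq 1$ we can write
\[ J^{k+1}A_{a}=\Delta^{-l}\sum_{|w|=l+1}b_{w}\,J^{k+1}w(A), \qquad b_{w} \in \C[[z]] . \]

Give ${\mathbb E}$ the valuation in which the variables $z$ have weight $1$ and the variables
$\overline{z}$ have weight $e+1$. The entries of
$\Delta^{-l}\sum b_{w}\overline{J^{k+1}w(A)}$ have valuation at least $-el+(e+1)(l+1-k)$, which
tends to infinity with $l$. Hence $(J^{k+1}A_{a},0)$ belongs to the ${\mathbb E}$-span of the vectors
$\big(J^{k+1}w(A),\overline{J^{k+1}w(A)}\big)$ with $|w| \geq 2$, because this span is closed. So
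there are finitely many $\gamma_{w} \in {\mathbb E}$ with
\[ J^{k+1}A_{a}=\sum\gamma_{w}J^{k+1}w(A), \qquad 0=\sum\overline{\gamma_{w}}J^{k+1}w(A) , \]
where we have conjugated the second equation. Take
$\hat{r}_{w}=\lambda\gamma_{w}+\overline{\lambda\gamma_{w}}$.
\end{proof}

Choose a non-zero $d \times d$ minor of the matrix $(A_{1},\ldots,A_{d})$. Let
$\hat{\Theta} \in \C[[z,\overline{z}]] \setminus \{0\}$ be a multiple of this minor that is also a
common denominator of the coefficients in (\ref{equ:rel1}) and (\ref{equ:rel2}). After multiplying it
by its conjugate we can assume that $\hat{\Theta}$ is real. By Borel's lemma it is the Taylor series
of a smooth real function $\Theta$.

\begin{pro}
\label{pro:good}
Let $\PP$ represent $\SSS$ and let $C \geq 1$ be an integer. There is $t_{C}>0$ such that the
conclusion of Theorem \ref{teo:uni}(a) holds at every point $p$ with $0<|p|<t_{C}$ and
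$|\Theta(p)| \geq |p|^{C}$.
\end{pro}

The next two subsections contain the proof.

\subsection{Approximation of jets by elements of the group}
Fix $\PP$, $C$ and an integer $N$ with
\[ N \geq 2(k+C), \qquad N>6C^{2}(27\kappa+1) . \]
Let $p \neq 0$ satisfy $|\Theta(p)| \geq |p|^{C}$, and put
\[ t=|p|, \qquad s=t^{2C^{2}}, \qquad \eta=s^{3\kappa}, \qquad \epsilon=s\eta^{8} . \]
The symbols $O$ and $o$ refer to $t \to 0$ and are uniform in $p$; they may depend on all the data
fixed so far. We always assume that $t$ is small. Since $\epsilon\eta=s^{27\kappa+1}$, our choices give
\begin{equation}
\label{equ:small}
t^{N/3}=o(\epsilon\eta), \qquad s^{k/2}=o(\epsilon\eta) .
\end{equation}

Let $T_{a}$ be the Taylor polynomial of degree $N$ of $A_{a}$ at $0$. Multiply (\ref{equ:rel1}) and
(\ref{equ:rel2}) by $\hat{\Theta}$, replace $A$ with $T$, and replace the resulting coefficients with
smooth functions having these Taylor series, real functions in the case of (\ref{equ:rel2}). The
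components that involve derivatives of order at most $k+1$ then hold up to $O(|z|^{N-k})$. Evaluating
at $p$ and dividing by $\Theta(p)$, we get
\begin{align}
J^{k}T_{a}(p)&=\sum_{b,c}q_{a}^{bc}\,J^{k}[T_{b},T_{c}](p)+O(t^{N/2}), \label{equ:num1} \\
\lambda J^{k+1}T_{a}(p)&=\sum_{|w| \geq 2}r_{w}\,J^{k+1}w(T)(p)+O(t^{N/2}), \label{equ:num2}
\end{align}
where $q_{a}^{bc} \in \C$ and $r_{w} \in \R$ are $O(t^{-C})$. In the same way, the chosen minor of
$(T_{1}(p),\ldots,T_{d}(p))$ has modulus at least a positive constant times $t^{C}$.

Let ${\mathfrak n}$ be the free nilpotent Lie algebra of class $N$ over ${\mathbb Q}$ on
$x_{1},\ldots,x_{m}$. Fix an ordered basis $(w_{j})$ of ${\mathfrak n}$ made of monomials, and put
$l_{j}=|w_{j}|$. The next lemma uses the classical coordinates of Malcev \cite{Ma}.

\begin{lem}
\label{lem:malcev}
There is an integer $R \geq 1$, independent of $p$, with the following property. Let
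$Y=\sum_{j}c_{j}w_{j}(T)$, where $c_{j} \in R{\mathbb Z}$ and $c_{j}=O(t^{-l_{j}/2})$. Then
$\|Y\|_{2t} \leq 1$, and there is $g \in \PP$, defined on $\B_{2t}$, with
$\|g-\exp Y\|_{2t}=O(t^{N/3})$.
\end{lem}
\begin{proof}
Let $u_{j}$ be the group word obtained from $w_{j}$ by replacing brackets with commutators.
Evaluated at the elements $e^{x_{a}}$ of the group $\exp{\mathfrak n}$, it has logarithm $w_{j}$ plus
terms of higher degree. By the Baker--Campbell--Hausdorff formula,
\[ \log\prod_{j}u_{j}^{y_{j}}=\sum_{j}\big(y_{j}+Q_{j}(y)\big)w_{j} . \]
Here $Q_{j}$ is a rational polynomial without constant term in the variables $y_{j'}$ with
$l_{j'}<l_{j}$, and it has weighted degree at most $l_{j}$ if $y_{j'}$ is given the weight $l_{j'}$.
Inverting this triangular system gives
\[ \exp\sum_{j}c_{j}w_{j}=\prod_{j}u_{j}^{P_{j}(c)} , \]
where $P_{j}$ is a rational polynomial without constant term and of weighted degree at most $l_{j}$.
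Let $R$ be a common denominator of the coefficients of the $P_{j}$. For $c$ as in the statement,
$P_{j}(c)$ is an integer of size $O(t^{-l_{j}/2})$.

The assignment $x_{a} \mapsto A_{a}$ defines a morphism from ${\mathfrak n}$ to the Lie algebra of
$N$-jets at $0$ of fields of order at least $2$. Hence
$g=\prod_{j}u_{j}(f_{1},\ldots,f_{m})^{P_{j}(c)}$ and $\exp Y$ have the same $N$-jet at $0$.

It remains to control the domain of $g$. The germs $u_{j}(f_{1},\ldots,f_{m})^{\pm 1}$ have
representatives in $\PP$ on a fixed ball, of the form $z+O(|z|^{l_{j}+1})$. Let $\rho=t^{2/3}$. On
$\B_{2\rho}$ the displacements of all the factors of $g$ add up to
\[ O\Big(\sum_{j}t^{-l_{j}/2}\rho^{l_{j}+1}\Big)=O(t^{1/6}\rho) , \]
and $\|Y\|_{2\rho}$ satisfies the same bound. So $g$ is defined on $\B_{\rho}$ as an element of $\PP$
(Lemma \ref{lem:prod}), and both $g$ and $\exp Y$ map $\B_{\rho}$ into $\B_{2\rho}$. The Schwarz lemma
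gives $\|g-\exp Y\|_{2t} \leq 4\rho\,(2t/\rho)^{N+1}=O(t^{N/3})$.
\end{proof}

The coefficients $c_{j}$ have to be integers. The next lemma shows that this costs almost no
precision, because rounding errors can be carried over to monomials of higher degree.

\begin{lem}
\label{lem:round}
For each $a$ and each $\lambda \in \{1,i\}$ there is a field $Y$ as in Lemma \ref{lem:malcev} with
$J^{k}Y(p)=\epsilon\lambda J^{k}T_{a}(p)+O(t^{N/2})$.
\end{lem}
\begin{proof}
Put $v_{j}=J^{k}w_{j}(T)(p)$. We claim that
\begin{equation}
\label{equ:carry}
v_{j}=\sum_{l_{j'}>l_{j}}r_{jj'}v_{j'}+O(t^{N/2}), \qquad r_{jj'} \in \R, \quad r_{jj'}=O(t^{-C}) .
\end{equation}
If $l_{j}=1$ we use (\ref{equ:num2}) with $\lambda=1$. If $w_{j}=[x_{b},w']$, we apply
$\beta_{k}(\,\cdot\,,J^{k+1}w'(T)(p))$ to the same relation for $T_{b}$; this expresses $v_{j}$ in
terms of the brackets $[w,w']$ with $|w| \geq 2$. In both cases we expand the terms of degree at most
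$N$ in the basis. The terms of higher degree contribute $O(t^{N-k-C})$ and go into the error. This
proves the claim.

By (\ref{equ:num2}) we also have $\epsilon\lambda J^{k}T_{a}(p)=\sum_{j}b_{j}v_{j}+O(t^{N/2})$ with
real coefficients $b_{j}=O(\epsilon t^{-C})$. We modify this expression successively for
$l=1,\ldots,N$. At step $l$, for each $j$ with $l_{j}=l$, we round the current coefficient $b_{j}$
towards zero to an element $c_{j}$ of $R{\mathbb Z}$, and we rewrite $(b_{j}-c_{j})v_{j}$ by means of
(\ref{equ:carry}). We have $|b_{j}-c_{j}| \leq \min(R,|b_{j}|)$. Hence each step adds an error
$O(t^{N/2})$, and by induction the coefficients not yet rounded at the beginning of step $l$ are both
$O(t^{-C})$ and $O(\epsilon t^{-Cl})$.

If $l \geq 2C$, the first bound gives $c_{j}=O(t^{-l/2})$. If $l<2C$, the second one gives
$c_{j}=O(1)$, since $\epsilon \leq t^{2C^{2}}$. After step $N$ the expression is
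$\sum_{j}c_{j}v_{j}+O(t^{N/2})$, as required.
\end{proof}

\subsection{Construction of the flows}
We now rescale the ball of center $p$ and radius $s$ and apply the criterion.

\begin{proof}[Proof of Proposition \ref{pro:good}]
We use the coordinate $\zeta$ given by $z=p+s\zeta$. Let $\tilde{T}_{a}$ be the Taylor polynomial of
degree $k$ of $T_{a}$ at $p$, and put $X_{a}(\zeta)=\tilde{T}_{a}(p+s\zeta)$. Then
$\|X_{a}\|_{2}=O(t^{2})$. Let us check that $(X_{a})$ is a $(1,s^{-2},\eta)$-system over $\C$ for the
pseudogroup $\PP$ written in this coordinate.

The field $\tilde{T}_{a}-\sum q_{a}^{bc}[\tilde{T}_{b},\tilde{T}_{c}]$ is a polynomial in $z-p$ of
degree less than $2k$, with coefficients $O(t^{-C})$. By (\ref{equ:beta}) and (\ref{equ:num1}), its
coefficients of degree less than $k$ are $O(t^{N/2})$. Since
$[X_{b},X_{c}](\zeta)=s[\tilde{T}_{b},\tilde{T}_{c}](p+s\zeta)$, we obtain
\[ \Big\| X_{a}-\sum_{b,c}s^{-1}q_{a}^{bc}[X_{b},X_{c}] \Big\|_{1}
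=O(t^{N/2}+t^{-C}s^{k})=o(\eta) . \]
Moreover $\sum_{b,c}s^{-1}|q_{a}^{bc}|=O(s^{-1}t^{-C})=o(s^{-2})$. This proves (S1).

Given $a$ and $\lambda \in \{1,i\}$, let $Y$ and $g$ be provided by Lemmas \ref{lem:round} and
\ref{lem:malcev}. The field $Y$ is bounded by $1$ on $\{|z-p|<t\}$. By Cauchy's inequalities, on
$\{|z-p|<2s\}$ it differs from its Taylor polynomial of degree $k$ at $p$ by $O((s/t)^{k+1})$, which is
$O(s^{k/2})$ because $s \leq t^{2}$. By Lemma \ref{lem:round} and (\ref{equ:small}), the expression of
$Y$ in the coordinate $\zeta$ is therefore
\[ s^{-1}Y(p+s\zeta)=\eta^{8}\big(\lambda X_{a}(\zeta)+o(\eta)\big), \qquad \zeta \in \B_{2} . \]
Its time one map is $Id+\eta^{8}(\lambda X_{a}+o(\eta))+O(\eta^{16})$ on $\B_{1}$. In the coordinate
$\zeta$, the map $g$ differs from this one by $O(s^{-1}t^{N/3})=o(\eta^{9})$. This proves (S2).

We have $\eta=s^{3\kappa} \leq (4s^{-2})^{-\kappa}$ as soon as $s \leq 1/4$. Theorem \ref{teo:crit}
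provides fields $X_{a}^{\infty}$ whose complex multiples are in the closure of $\PP$, and
$X_{a}^{\infty}(0)=T_{a}(p)+O(\sqrt{\eta})$. Since $\sqrt{\eta}=o(t^{C})$, the chosen minor of
$(X_{1}^{\infty}(0),\ldots,X_{d}^{\infty}(0))$ does not vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:uni}]
Let $\Omega$ be the set of points at which the conclusion of (a) holds. It is open. Let $\theta$ be the
order of $\hat{\Theta}$; it is positive because $\hat{\Theta}$ is a multiple of a minor of
$(A_{1},\ldots,A_{d})$. There is a real direction $v$ such that $|\partial_{v}^{\theta}\Theta|$ is
bounded below by a positive constant on a ball $B$ centered at $0$. We use the standard sublevel set
estimate (cf. \cite{CCW}): if a smooth real function $\phi$ satisfies $|\phi^{(\theta)}| \geq 1$ on an
interval, then $\{|\phi| \leq \tau\}$ has length at most $c_{\theta}\tau^{1/\theta}$. Applied on the
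lines parallel to $v$, it gives $\mathrm{vol}(B \cap \{|\Theta| \leq \tau\})=O(\tau^{1/\theta})$.

By Proposition \ref{pro:good}, we have $\B_{r} \setminus \Omega \subset \{|\Theta| \leq r^{C}\}$ for
$r<t_{C}$. Hence $\mathrm{vol}(\B_{r} \setminus \Omega)=O(r^{C/\theta})$ for every $C$, and the
complement of $\Omega$ is flat.

Let $p \in \Omega$. The holomorphic map
\[ (\tau_{1},\ldots,\tau_{d}) \mapsto \exp(\tau_{1}X_{1}) \circ \cdots \circ \exp(\tau_{d}X_{d})(p) \]
is an embedding near $0 \in \C^{d}$. By Remark \ref{rem:orbits} its image lies in the closure of the
orbit of $p$, which proves (b). The same remark proves (c).
\end{proof}

\subsection{Consequences}
A {\it formal foliation} of dimension $l$ is an $l$-dimensional $\hat{K}_{n}$-space of vector fields
with coefficients in $\hat{K}_{n}$ that is closed under the bracket.

\begin{cor}
\label{cor:fol}
Let $G$ be a subgroup of $\diff{}$ such that $G^{1}$ is not solvable. Assume either that $G$ preserves
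no formal foliation of dimension strictly between $0$ and $n$, or that $n=2$ and $G^{1}$ preserves
$dx \wedge dy$. Then $d(G)=n$, and so the orbits of the points of $\Omega$ are locally dense.
\end{cor}
\begin{proof}
Choose $j$ realizing the minimum in the definition of $d(G)$, and let $H=(G^{1})^{(j)}$. The
$\hat{K}_{n}$-span of $\log H$ is $G$-invariant because $H$ is normal in $G$. It is closed under the
bracket by the first paragraph of the proof of Lemma \ref{lem:rel1}, where the argument that
${\mathfrak h}$ is a Lie algebra is valid for every $j$. So it is an invariant formal foliation of
dimension $d(G) \geq 1$. This settles the first case.

In the second case the elements of $\log H$ are formal Hamiltonian fields. If $d(G)=1$ they are
collinear, so their Hamiltonians have vanishing Poisson brackets and the fields commute. Then $H$ is
abelian and $G^{1}$ is solvable, a contradiction.
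\end{proof}

The maps $(x+y^{2},y)$ and $(x,y+x^{2})$ generate a free group, since an alternating product of $l$
non-trivial powers of them has degree $2^{l}$. Thus Corollary \ref{cor:fol} applies to the example in
the introduction.

\begin{rem}
\label{rem:sharp}
Let $\Gamma$ be a non-solvable group of germs of $(\C,0)$ tangent to the identity, and let
$G=\Gamma^{d}$ act on the first $d$ coordinates of $\C^{n}$. Then $d(G)=d$ and every orbit lies in an
affine subspace of dimension $d$, so the dimension in Theorem \ref{teo:uni} is optimal. If $\Gamma$ has
real coefficients, the hypersurface $\{\mathrm{Im}\,z_{1}=0\}$ is invariant and does not meet $\Omega$
near $0$. So the exceptional set of Theorem \ref{teo:uni} need not be contained in a countable union of
proper complex analytic sets.
\end{rem}

\section{Groups with non-solvable linear part}
When ${\mathfrak p}(G) \neq 0$, the criterion applies directly to a family of linear vector fields.

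\begin{proof}[Proof of Theorem \ref{teo:lin}]
Let ${\mathfrak l}$ be the Lie algebra of $\overline{j^{1}G}$, and choose $l$ with
${\mathfrak p}:={\mathfrak p}(G)={\mathfrak l}^{(l)}$. Let $A_{1},\ldots,A_{m}$ be a real basis of
${\mathfrak p}$ with $\|A_{a}\|_{1} \leq 1$. Since $[{\mathfrak p},{\mathfrak p}]={\mathfrak p}$, there are
exact relations $A_{a}=\sum q_{a}^{bc}[A_{b},A_{c}]$ with real coefficients. Fix $K \geq 1$ with
$\sum_{b,c}|q_{a}^{bc}| \leq K$ for all $a$.

We call the members of a family its brackets of depth $0$, and we call the bracket of two brackets of
depth $j$ a bracket of depth $j+1$. The brackets of depth $l$ of any family in ${\mathfrak l}$ lie in
${\mathfrak p}$, and those of $(A_{a})$ span ${\mathfrak p}$. So we can fix $0<\eta \leq (4K)^{-\kappa}$
such that the brackets of depth $l$ of $(A_{a}')$ span ${\mathfrak p}$ whenever
$A_{a}' \in {\mathfrak l}$ and $\|A_{a}'-A_{a}\|_{1} \leq 4\sqrt{\eta}$.

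The matrix $\exp(\eta^{8}A_{a})$ belongs to $\overline{j^{1}G}$ and is within $\eta^{16}$ of
$Id+\eta^{8}A_{a}$. Hence there is $g_{a} \in G$ with
\[ \|D_{0}g_{a}-Id-\eta^{8}A_{a}\|_{1}<\eta^{9} . \]
Put $\SSS=\{g_{1},\ldots,g_{m}\}$ and let $\PP$ represent $\SSS$. The maps $r^{-1}g_{a}(rz)$ converge
to $D_{0}g_{a}$ uniformly on $\B_{1}$ as $r \to 0$. After conjugating $\PP$ by a homothety we can
therefore assume that $(A_{a})$ is a $(1,K,\eta)$-system over $\R$ for $\PP$. Let $X_{a}^{\infty}$ be
the fields given by Theorem \ref{teo:crit}.

Every element of $\PP$ defined at $0$ fixes $0$, and its derivative there belongs to $j^{1}G$. It follows
that $X_{a}^{\infty}(0)=0$ and $D_{0}X_{a}^{\infty} \in {\mathfrak l}$. Cauchy's inequality gives
$\|D_{0}X_{a}^{\infty}-A_{a}\|_{1} \leq 4\sqrt{\eta}$. The brackets of depth $l$ of $(X_{a}^{\infty})$ are
in the closure of $\PP$ by Lemma \ref{lem:euler}, and their linear parts span ${\mathfrak p}$. This proves
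(a) on $\B_{1/2}$. Let $Y_{a}$ be a field as in (a) with linear part $A_{a}$.

The matrices that vanish on a given complex hyperplane form a solvable Lie algebra. Hence the common
kernel of the $A_{a}$ has codimension at least $2$, and there are two components of the fields
$Y_{1},\ldots,Y_{m}$ whose differentials at $0$ are independent. On a small ball $V$ their common zero
set is a submanifold of codimension $2$. Outside it some $Y_{a}$ does not vanish. By Remark
\ref{rem:orbits}, the closure of the orbit of such a point contains an arc through it, so the point is
recurrent. This proves (b).

Under the hypothesis of (c), the vectors $A_{a}v$ span $\C^{n}$ over $\R$ for every unit vector $v$. We
have $Y_{a}(z)/|z|=A_{a}(z/|z|)+O(|z|)$. By compactness of the sphere, the $Y_{a}$ span the real tangent
space at every point of $V \setminus \{0\}$ if $V$ is small. Remark \ref{rem:orbits} gives (c).
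\end{proof}

To finish we use the following facts on a subgroup $H$ of $\mathrm{GL}(n,\C)$, proved by Rib\'{o}n in
\cite[Sections 5.1 and 5.3]{Ri}. The group $\overline{H}_{0}$ is not solvable if $H$ is not virtually
solvable and all its eigenvalues have modulus $1$. The same conclusion holds if all finite index
subgroups of $H$ are irreducible and either $\overline{H}_{0}$ contains a non-scalar matrix or
$\overline{H}$ has non-discrete image in $\mathrm{PGL}(n,\C)$.

\begin{proof}[Proof of Theorem \ref{teo:main}]
If $G^{1}$ is not solvable we apply Theorem \ref{teo:uni}. Assume that $G^{1}$ is solvable, and recall
that $G/G^{1} \simeq j^{1}G$. Condition (1) cannot hold, since a group of unipotent matrices is solvable
by Kolchin's theorem. Under Condition (2) the group $j^{1}G$ is not virtually solvable. By the facts just
quoted, each of Conditions (2), (4) and (5) therefore implies Condition (3). Hence
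${\mathfrak p}(G) \neq 0$ and Theorem \ref{teo:lin} applies. We take for $\Omega$ the complement in $V$ of
the submanifold in item (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} M. Belliart, Sur certains pseudogroupes de biholomorphismes locaux de $(\C^{n},0)$,
{\it Bull. Soc. Math. France} 129 (2001), 259--284.

\bibitem{BG} E. Breuillard and T. Gelander, On dense free subgroups of Lie groups,
{\it J. Algebra} 261 (2003), 448--467.

\bibitem{CCW} A. Carbery, M. Christ and J. Wright, Multidimensional van der Corput and sublevel set
estimates, {\it J. Amer. Math. Soc.} 12 (1999), 981--1015.

\bibitem{DN} C. M. Dawson and M. A. Nielsen, The Solovay--Kitaev algorithm,
{\it Quantum Inf. Comput.} 6 (2006), 81--95.

\bibitem{Gh} \'{E}. Ghys, Sur les groupes engendr\'{e}s par des diff\'{e}omorphismes proches de
l'identit\'{e}, {\it Bol. Soc. Brasil. Mat.} 24 (1993), 137--178.

\bibitem{LR} F. Loray and J. C. Rebelo, Minimal, rigid foliations by curves on
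$\C{\mathbb P}^{n}$, {\it J. Eur. Math. Soc.} 5 (2003), 147--201.

\bibitem{Ma} A. I. Malcev, On a class of homogeneous spaces,
{\it Izv. Akad. Nauk SSSR Ser. Mat.} 13 (1949), 9--32.

\bibitem{Na} I. Nakai, Separatrices for non solvable dynamics on $\C,0$,
{\it Ann. Inst. Fourier} 44 (1994), 569--599.

\bibitem{Pi} G. Pisier, Remarques sur un r\'{e}sultat non publi\'{e} de B. Maurey,
{\it S\'{e}minaire d'Analyse Fonctionnelle 1980--1981}, \'{E}cole Polytechnique, Exp. V.

\bibitem{RR} J. C. Rebelo and H. Reis, Discrete orbits, recurrence and solvable subgroups of
$\mathrm{Diff}(\C^{2},0)$, {\it J. Geom. Anal.} 27 (2017); arXiv:1406.0461.

\bibitem{Ri} J. Rib\'{o}n, Recurrent orbits of subgroups of local complex analytic diffeomorphisms,
{\it Math. Z.} 285 (2017); arXiv:1509.01153.

\bibitem{Ri2} J. Rib\'{o}n, Stability of closed leaves holomorphic foliations via torsion behavior of
groups of germs, arXiv:2609.16234.

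\bibitem{Sh} A. A. Shcherbakov, On the density of an orbit of a pseudogroup of conformal mappings and a
generalization of the Khudai-Verenov theorem, {\it Vestnik Moskov. Univ. Ser. I Mat. Mekh.} (1982),
no. 4, 10--15.

\end{thebibliography}
\end{document}
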